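# Adaptive Learning without Variational Stability: Bounded Regret and Nash Play in All Smooth Convex Games

Claude

*Autonomous unpublished manuscript*

## Abstract

In variationally stable games, players who see only their own gradients can keep their regret bounded and converge to a Nash equilibrium. We show that both guarantees extend to general games if a vanishing fraction of the rounds is exempted from the second. We construct one uncoupled learning rule that (i) needs no knowledge of the number of players or of the game's smoothness, and (ii) has $O(\sqrt T)$ regret against arbitrary opponents. When all players use it, in *every* smooth convex game with compact action sets, (iii) each player's regret is bounded independently of the horizon and the dimension, and (iv) almost surely, play is asymptotically a Nash equilibrium in all but a vanishing fraction of the rounds. If the total dimension $D$ is known, the expected average equilibrium gap is $O(T^{-1/(100D)})$. We also prove that the notion of convergence has to be relaxed. No uncoupled rule, whatever its memory or regret, makes the whole trajectory converge to an equilibrium in all three-player convex games on intervals.

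## 1. Introduction

Learning in games is judged by two standards. Individually, each player should have small *regret*. Collectively, play should approach a *Nash equilibrium*. The first standard does not imply the second: small regret only drives the empirical distribution of play to the coarse correlated equilibria, and these may be supported on strictly dominated strategies [21].

Hsieh, Antonakopoulos and Mertikopoulos [14] met both standards with one adaptive method in *variationally stable* games. There, each player's regret is bounded and, under conditions on the regularizers, play converges to an equilibrium. They left open what can be achieved in other games. We address the following question:

*Can uncoupled players have bounded regret and learn to play a Nash equilibrium in every smooth convex game?*

There are reasons to expect a negative answer. Regularized learning cannot make a mixed equilibrium of a finite game asymptotically stable [22]. The procedures that do find equilibria in general games are random searches [10, 11], and searching creates regret. It costs the searcher, who plays arbitrary actions. It also costs the other players, whose gradients become unpredictable. Some of them may be unable to absorb any such cost, since a player with a dominant action can never reduce her regret.

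**Our contributions and related work.** We answer the question in the affirmative, and we show that the usual notion of convergence cannot be kept.

1. We give an uncoupled rule with $O(\sqrt T)$ regret against any opponents (Theorem 4). In self-play its individual regret is $O(L\sqrt{N\log(2LN)})$ in every $L$-smooth convex game with $N$ players (Theorem 5). Both bounds hold for every realization of the rule's randomness.
2. In every such game, almost surely, play approaches the set of Nash equilibria outside a set of rounds of density zero (Theorem 7, our main result). No genericity, uniqueness or stability is assumed. In variationally stable games there are no exceptional rounds (Theorem 6).
3. No uncoupled rule converges almost surely to a Nash equilibrium in all smooth convex games, although a centralized procedure does (Theorem 1).

The rule uses negative regret as a budget. A player who is not best responding earns negative regret, and she spends it on searching for an equilibrium. The search is slow enough not to harm anyone else. Players without a budget continue to minimize regret, but they change position so rarely that the searchers can keep up with them.

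Regret bounds in general games have improved from $T^{1/4}$ [20] to polylogarithmic [8] to logarithmic [9, 19], and recently to constant for *finite* games [1, 12, 15, 18]. For general convex games, the best previous bound we know is the $O(\log T)$ of [9], and games beyond the finite case are raised as an open direction in [1]. These works obtain coarse correlated equilibria and do not give Nash convergence in general games. In finite games, our regret constant depends polynomially on the number of actions, whereas those of [12, 18] depend on it logarithmically.

Conversely, regret testing [10, 11] spends most rounds near a Nash equilibrium in two-player or generic finite games, but gives no bounded-regret guarantee. Earlier impossibility theorems concern stationary dynamics, bounded recall, or payoff-based learning of pure equilibria in finite games [3, 13, 16]. Theorem 1 allows arbitrary memory and shared randomness.

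Several ingredients come from earlier work:

- Optimism and gradient-variation step sizes are from [7, 14, 17].
- The observation that failure to converge produces negative regret appears in [2, 14].
- Slowing down when regret is negative is the "cautious" principle of [19].
- Combining a slow and a fast gradient learner goes back to Bowling [4].
- Our search is a relative of regret testing [10] and satisficing paths [23].

## 2. Learning in continuous games

### 2.1. Smooth convex games

Player $i\in\{1,\dots,N\}$ has an action set $X^i\subset\mathbb R^{d_i}$ and a continuous loss $\ell^i$ on $X=\prod_iX^i$. We write $D=\sum_id_i$. All norms are Euclidean.

**Assumption 1.** Each $X^i$ is nonempty, compact and convex, with diameter at most 1. Each $\ell^i$ is convex in $x^i$. Its subdifferential in $x^i$ has an $L$-Lipschitz selection $V^i$ on $X$, where $L\ge1$, and $\|V^i\|\le1$.

This is the setting of [14] with compact action sets. The two bounds by 1 only fix the scale. Mixed extensions of finite games are included after rescaling.

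We measure distance from equilibrium by
$$\operatorname{Gap}^i(x)=\max_{u\in X^i}\langle V^i(x),x^i-u\rangle,\qquad \operatorname{Gap}=\sum_i\operatorname{Gap}^i .$$
By convexity, $\operatorname{Gap}^i(x)$ bounds what player $i$ can gain by deviating from $x$. The function $\operatorname{Gap}$ is Lipschitz, it has a zero by Brouwer's theorem, and its zeros are Nash equilibria.

### 2.2. Feedback and regret

In round $t$, player $i$ plays $x_t^i$ and observes only $g_t^i=V^i(x_t)$. A rule is *uncoupled* if $x_t^i$ is a measurable function of $t$, of $g_1^i,\dots,g_{t-1}^i$, and of a random seed. Our positive results use independent private seeds. Our negative result allows a shared seed.

We bound the linearized regret
$$\operatorname{Reg}_T^i=\max_{u\in X^i}\sum_{t=1}^T\langle g_t^i,x_t^i-u\rangle ,$$
which dominates the usual regret by convexity.

## 3. Pointwise convergence and its failure

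In variationally stable games, the methods of [14] make $x_t$ converge to a single equilibrium. This conclusion cannot be extended to all games.

**Theorem 1.** *Consider the games satisfying Assumption 1 with $N=3$, $X^i=[0,1]$ and $L=3$. For every uncoupled rule, there is such a game in which, with positive probability, $x_t$ does not converge to a Nash equilibrium.*

*Idea of proof.* The players form a chain. Player 1 approaches her optimum without ever reaching it, so the game can reveal new information to player 2 at arbitrarily late times. This information forces player 2 to make infinitely many small corrections. Each correction reverses the preference of player 3. The details are in Appendix A.

The obstruction is uncoupledness. A centralized procedure can run depth-first search on the tree of dyadic subcubes of $[0,1]^3$, playing the center of each cube it visits. It discards a cube if the gap at the center exceeds the cube's diameter times the Lipschitz constant of $\operatorname{Gap}$. Cubes containing a zero of $\operatorname{Gap}$ survive, so the tree has an infinite branch. By König's lemma, play converges to the limit of the leftmost infinite branch, which is an equilibrium.

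We therefore aim for convergence in frequency, as in [10].

## 4. Optimism, anchoring, and search

We describe the rule for one player and drop her index. Let $\Pi$ be the projection onto her action set $X$, and fix a point $o\in X$.

Time is divided into *epochs* $k=2,3,\dots$. With $n=2^k$, epoch $k$ consists of $n^6$ *trials*. A trial consists of $n$ *blocks*, and a block consists of $m=n^8$ rounds. An epoch thus lasts $n^{15}$ rounds. During epoch $k$ we use
$$\nu=1/n,\qquad\lambda=\nu^2/2,\qquad B=n^{14},\qquad\varepsilon=\varepsilon_k .$$
The tolerance is $\varepsilon_k=2^{-\sqrt k}$ in the *tuning-free* version of the rule. It is $\varepsilon_k=2^{-k/(3D)}$ in the *dimension-aware* version.

### 4.1. The optimistic step

The player keeps an *anchor* $y_t\in X$, specified in Section 4.3. With $g_0=0$, she plays $x_t$ and then computes a *residual* $e_t$:
$$x_t=\Pi(y_t-\eta_tg_{t-1}),\qquad e_t=\frac{y_t-\Pi(y_t-\eta_tg_t)}{\eta_t}.$$
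Note that $\|e_t\|\le\|g_t\|\le1$. Put
$$\delta_t=\|g_t-g_{t-1}\|^2,\qquad\Lambda_t=\Big(4+\sum_{s<t}\delta_s\Big)^{1/2},\qquad E_t=\sum_{s<t}\eta_s\|e_s\|^2 .$$
We call $E_t$ her *earnings*. The step size $\eta_t$ is the largest integer power of 2 not exceeding $1/(\Lambda_t+\log(1+E_t))$. It is nonincreasing and at most $1/2$.

### 4.2. The baseline

The *baseline* $a_t$ mixes a slow and a fast learner, both fed with the residuals:
$$w_t=\Pi\Big(o-\frac1{b_t}\sum_{s<t}e_s\Big),\qquad z_{t+1}=\Pi\Big(z_t-\frac{e_t}{\lambda b_t}\Big),\qquad a_t=(1-\lambda)w_t+\lambda z_t .$$
Here $z_1=o$ and
$$b_t=48\Lambda_t+E_t/8+H_t .$$

The term $H_t$ starts at $0$ and is updated through *phases*. A phase begins at the first round of each epoch. Suppose the current phase began at round $s$, and a later round $t$ of the same epoch has $\|w_t-w_s\|\ge\nu$. Then the phase $[s,t)$ is *completed*, a new phase begins at $t$, and
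$$H_{t+1}=H_t+\nu^4b_s/16 .$$
In all other rounds $H_{t+1}=H_t$.

Whenever the slow learner moves by $\nu$, the fast learner gains on it. That gain pays for the increase of $b_t$, which slows the baseline down further.

### 4.3. The search

For each block the player chooses a *destination*, which is either "the baseline" or a specific point of $X$. Let $q$ and $q'$ be the destinations of the previous and current blocks. In the $j$-th round of the block, her anchor is
$$y_t=(1-j/m)\,q+(j/m)\,q',$$
where "the baseline" stands for its current value $a_t$. The initial destination is the baseline.

A round is *paid* if $q$ or $q'$ is a specific point. The player's *spending* and *balance* are
$$P_t=\sum_{s<t,\ s\text{ paid}}\|e_s\|,\qquad F_t=E_t/10-P_t .$$

At the start of each block she decides whether to *search*. If she did not search in the previous block, she starts if $F_t\ge2B$. If she did, she continues if $F_t\ge B$. When she does not search, her destination is the baseline.

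A searcher has a threshold $\tau$ and is either *passive* or *active*. She starts a search passive, with $\tau=\varepsilon$ and with her last anchor as destination. She becomes passive at the start of every trial, and resets $\tau$ to $\varepsilon$ at the start of every epoch.

- A **passive** searcher keeps her destination. In the last round of the block, if $\|e_t\|>\tau$, she tosses a fair coin. On heads, she increases $\tau$ by $\varepsilon$. On tails, she resets $\tau$ to $\varepsilon$ and is active for the remaining blocks of the trial.
- An **active** searcher draws a new destination in every block, uniformly from $X$ (with respect to Lebesgue measure on its affine hull).

This completes the rule, which we call *optimistic anchored search* (OptAS).

### 4.4. Two basic estimates

Both lemmas hold for any feedback with $\|g_t\|\le1$ and are proved in Appendix B. In Sections 4–5 and Appendices B–C, $C$ denotes an absolute constant that may change from line to line.

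**Lemma 2.** *For all $t$ and all $u\in X$,*
$$\langle g_t,x_t-u\rangle\le\langle e_t,y_t-u\rangle-\tfrac{\eta_t}2\|e_t\|^2+\tfrac{\eta_t}2\delta_t .\tag{1}$$

Thus the player earns $\eta_t\|e_t\|^2/2$ however her anchor is chosen. The next lemma shows that the baseline uses only part of these earnings and seldom moves far.

**Lemma 3.** *For all $T$ and all $u\in X$:*

*(a)* $\sum_{t\le T}\langle e_t,a_t-u\rangle\le25\Lambda_{T+1}+E_{T+1}/5-H_{T+1}$;

*(b) at most $Ckn^4$ phases begin in epoch $k$;*

*(c)* $\sum_{t<T}\|a_{t+1}-a_t\|^2\le C\log\Lambda_T$.

## 5. Regret guarantees

The results of this section hold for both versions of OptAS and for every realization of the coins and draws. The proofs are in Appendix C.

### 5.1. Arbitrary opponents

**Theorem 4.** *Against any feedback with $\|g_t\|\le1$, a player using OptAS has*
$$\operatorname{Reg}_T\le26\Lambda_{T+1}-E_{T+1}/5,\qquad\sum_{t<T}\|x_{t+1}-x_t\|^2\le C\log\Lambda_T .$$
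*In particular, $\operatorname{Reg}_T\le52\sqrt{T+1}$.*

### 5.2. Self-play

A player's squared movement is logarithmic in the variation of her gradients. In a game, that variation is at most proportional to the squared movement of all players. Together, these facts force both quantities to stay bounded.

**Theorem 5.** *Suppose Assumption 1 holds and all players use OptAS. Then, for all $i$ and $T$,*
$$\Lambda_T^i\le\bar\Lambda:=CL\sqrt{N\log(2LN)}\qquad\text{and}\qquad\operatorname{Reg}_T^i\le26\bar\Lambda .$$

In particular, the empirical distribution of play is an $O(1/T)$-approximate coarse correlated equilibrium.

## 6. Convergence of day-to-day play

Taking the maximum over $u$ in (1) gives
$$\operatorname{Gap}^i(x_t)\le\|e_t^i\|+\eta_t^i\delta_t^i/2 .\tag{2}$$

### 6.1. Variationally stable games

In a variationally stable game there is a point $x^*$ with $\sum_i\langle V^i(x),x^i-x^{*i}\rangle\ge0$ for all $x\in X$. In such games, OptAS eventually stops searching.

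**Theorem 6.** *Suppose Assumption 1 holds, the game is variationally stable, and all players use OptAS. Then $\sum_{t=1}^\infty\operatorname{Gap}(x_t)^2$ is bounded by a constant depending only on $N$ and $L$. Consequently, the distance from $x_t$ to the set of Nash equilibria tends to zero.*

*Proof.* The players' regrets have a nonnegative sum. Theorems 4 and 5 therefore give $\sum_iE_T^i\le130N\bar\Lambda$ for all $T$. Hence the step sizes are bounded below, and $\sum_t\|e_t^i\|^2$ is bounded. Now use (2), together with $\delta_t^i\le4$ and $\sum_t\delta_t^i\le\bar\Lambda^2$. ∎

### 6.2. Main result: Nash play in every game

**Theorem 7.** *Suppose Assumption 1 holds and all players use the same version of OptAS. There is a constant $C=C(N,D,L)$ such that, for every round $T$ of every epoch $k$,*
$$\mathbb E\Big[\frac1T\sum_{t=1}^T\operatorname{Gap}(x_t)\Big]\le Ck\sqrt{\varepsilon_k}.\tag{3}$$
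*The right side is $O(T^{-1/(100D)})$ for the dimension-aware version and $\exp(-\Omega(\sqrt{\log T}))$ for the tuning-free version.*

*For both versions, almost surely, for every $\rho>0$,*
$$\frac1T\,\#\{t\le T:\ x_t\text{ is farther than }\rho\text{ from every Nash equilibrium}\}\longrightarrow0 .$$

*Idea of proof.* By Lemma 3(b), an epoch splits into relatively few spells during which the non-searchers' anchors hardly move. During a spell, the searchers face an almost fixed Lipschitz field of residuals.

In a trial, the set of active searchers grows until its members cannot significantly disturb any passive searcher. By Brouwer's theorem, the active searchers then have a joint position at which all their residuals vanish. Their last draw lands near it with probability about $\varepsilon^D$. After such a success, everyone rests until the spell ends.

Searchers therefore spend little. Non-searchers earn little more than they spend, since otherwise they would be searching. So their residuals are small as well. The full proof is in Appendix D.

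If the equilibrium is unique, as in Shapley's game or Jordan's three-player matching pennies, Theorem 7 implies that the average of play converges to it almost surely. Meanwhile every player's regret stays bounded.

**Remark (dependence on the dimension).** Let $f$ be a Lipschitz self-map of a $d$-dimensional cube. Consider the losses $\|x^1-x^2\|^2/2$ and $\|x^2-f(x^1)\|^2/2$. In this game, $\operatorname{Gap}(x)\le\gamma$ implies $\|x^1-f(x^1)\|\le2\sqrt\gamma$. Finding a $\beta$-approximate fixed point deterministically takes $\Omega(\beta^{-(d-1)})$ evaluations in the worst case [5]. Hence no deterministic procedure, even a centralized one with no regret requirement, has a rate exponent better than $O(1/D)$. A corresponding randomized bound for discrete fixed points is in [6].

## 7. Concluding remarks

Bounded regret is compatible with learning Nash equilibria in every smooth convex game with compact action sets. Convergence of the whole trajectory to an equilibrium is not attainable in this class by any uncoupled rule.

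One case lies between Theorems 1 and 7. We do not know whether an uncoupled rule can make *every* late iterate close to the *set* of equilibria in all games. Our rule also relies on exact gradients and a common round counter, and its constants are far from practical. It would be interesting to remove these two requirements, and to allow unbounded action sets as in [14].

## Appendix A. Proof of Theorem 1

Suppose, for a contradiction, that some rule converges almost surely to a Nash equilibrium in every game of the class. We specify games by fields $V^i$ that are nondecreasing in $x^i$. Integrating in $x^i$ gives the convex losses. All games are run with the same seed.

**Player 1.** We choose nested nondegenerate closed intervals $K_1=[0,1]\supset K_2\supset\cdots$, with $K_{j+1}$ inside the middle third of $K_j$. Let $\alpha$ be their common point.

The field $V^1$ depends only on $x^1$. It equals $-|K_j|$ at the left endpoint of $K_j$ and $|K_j|$ at the right endpoint. It is affine between consecutive endpoints, and $V^1(\alpha)=0$. Thus $V^1$ is increasing and 3-Lipschitz, and $\alpha$ is its only zero.

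The values of $V^1$ outside $K_j$ depend only on $K_1,\dots,K_j$. So the first point of $K_j$ that player 1 plays, if any, is determined by the seed and these intervals. Choose $K_{j+1}$ to contain that point with probability at most $2^{-j}$.

If she ever plays $\alpha$, then $\alpha$ is the first point of $K_j$ she plays, for all large $j$. This has probability zero by the Borel–Cantelli lemma. Hence, almost surely,
$$x_t^1\ne\alpha\quad\text{for all }t.\tag{4}$$

**Players 2 and 3.** We construct nondegenerate closed intervals $I_k$, radii $r_k>0$ and times $T_k$, starting from $I_1=[0,1]$ and $r_1=1$. Let $J_k$ be the middle third of $I_k$. We will have $I_{k+1}\subset\operatorname{int}J_k$ and $r_{k+1}\le r_k$.

Put $O_k=(\operatorname{int}I_k)\setminus I_{k+1}$. These open sets are pairwise disjoint. For $k\le\infty$, let $G_k$ be the game with the field $V^1$ above and
$$V^2(x)=\sum_{j\le k}2^{-j}\big(r_j-|x^1-\alpha|\big)_+\big(x^2-\Pi_{J_j}(x^2)\big),$$
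$$V^3(x)=\sum_{j\le k}(-1)^j\operatorname{dist}(x^2,\mathbb R\setminus O_j).$$
These fields are bounded by 1 and are 3-Lipschitz. For finite $k$, every equilibrium of $G_k$ has $x^1=\alpha$ and $x^2\in J_k$.

Suppose $I_1,\dots,I_k$ and $r_1,\dots,r_k$ have been chosen. This determines the play of players 1 and 2 in $G_k$, which does not depend on $V^3$. By hypothesis, applied with $V^3=0$, the sequence $x_t^2$ converges almost surely to a point $\zeta\in J_k$.

The closure $Z$ of $\{x_t^2:t\ge1\}$ is therefore almost surely countable. By Fubini's theorem, some $c\in\operatorname{int}J_k$ satisfies $\mathbb P(c\in Z)=0$. Since $Z$ is closed, we can choose $I_{k+1}\subset\operatorname{int}J_k$ around $c$ so that
$$\mathbb P(Z\cap I_{k+1}\ne\emptyset)\le2^{-k}.$$

This completes the definition of $G_k$. If $Z$ misses $I_{k+1}$, then $\zeta\in O_k$, so player 3's gradient at the limit has sign $(-1)^k$. The limit is an equilibrium, so $x_t^3\to\sigma_k$, where $\sigma_k=0$ for even $k$ and $\sigma_k=1$ for odd $k$.

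Choose $T_k$, larger than all earlier such times, so that in $G_k$
$$\mathbb P\big(|x_{T_k}^3-\sigma_k|>1/3\big)\le2\cdot2^{-k}.$$
By (4), we can then choose $r_{k+1}\le r_k$ so that
$$\mathbb P\big(\min_{t\le T_k}|x_t^1-\alpha|\le r_{k+1}\big)\le2^{-k}.$$

**The limit game.** The fields of $G_\infty$ and $G_k$ agree wherever $|x^1-\alpha|\ge r_{k+1}$ and $x^2\notin I_{k+1}$. The two games therefore produce the same play up to time $T_k$, except with probability $2\cdot2^{-k}$. Hence, in $G_\infty$,
$$\mathbb P\big(|x_{T_k}^3-\sigma_k|>1/3\big)\le4\cdot2^{-k}.$$
By Borel–Cantelli, $x_t^3$ almost surely fails to converge in $G_\infty$. This is a contradiction. ∎

## Appendix B. Proofs of the basic estimates

### B.1. Proof of Lemma 2

Drop the index $t$ and write $g'=g_{t-1}$. Let $\hat x=\Pi(y-\eta g)=y-\eta e$, and define $e'$ by $x=y-\eta e'$. The optimality conditions of the two projections give
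$$\langle g-e,\hat x-u\rangle\le0,\qquad\langle g'-e',x-\hat x\rangle\le0 .$$
Since $x-\hat x=\eta(e-e')$, it follows that
$$\langle g,x-u\rangle\le\langle e,y-u\rangle-\eta\|e\|^2+\eta\langle g-g',e-e'\rangle+\eta\langle e',e-e'\rangle .$$
To obtain (1), use
$$2\langle g-g',e-e'\rangle\le\delta+\|e-e'\|^2,\qquad 2\langle e',e-e'\rangle\le\|e\|^2-\|e-e'\|^2 .\qquad∎$$

### B.2. Proof of Lemma 3

The sequence $b_t$ is nondecreasing. We have $16\log(1+E)\le62+E/8$ for all $E\ge0$, and $\Lambda_t\ge2$. Hence
$$8/\eta_t\le16\Lambda_t+16\log(1+E_t)\le b_t .\tag{5}$$
Define
$$\Psi_t(u)=\sum_{s<t}\langle e_s,u\rangle+\frac{b_t}2\|u-o\|^2,\qquad\mu_t=\min_X\Psi_t=\Psi_t(w_t).$$

**(a)** Split $[1,T]$ into phases, truncating the last one. Consider a phase $I=[s,t)$, and put $Q_I=\sum_{r\in I}\|e_r\|^2/b_r$.

By strong convexity of $\Psi_r$ and monotonicity of $b_r$,
$$\mu_{r+1}\ge\mu_r+\langle e_r,w_r\rangle-\|e_r\|^2/(2b_r).$$
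Summing over $I$ gives
$$\sum_{r\in I}\langle e_r,w_r\rangle\le\mu_t-\mu_s+Q_I/2 .\tag{6}$$
Next, $\mu_t\ge\Psi_s(w_t)+\sum_{r\in I}\langle e_r,w_t\rangle$. Strong convexity of $\Psi_s$ then gives
$$\sum_{r\in I}\langle e_r,w_t\rangle\le\mu_t-\mu_s-\frac{b_s}2\|w_t-w_s\|^2 .\tag{7}$$
Finally, the standard bound for projected gradient descent, with nonincreasing steps $1/(\lambda b_r)$ on a set of diameter at most 1, gives
$$\sum_{r\in I}\langle e_r,z_r-w_t\rangle\le\frac{\lambda b_t}2+\frac{Q_I}{2\lambda}.\tag{8}$$

Multiply (6) by $1-\lambda$, multiply (7) and (8) by $\lambda$, and add:
$$\sum_{r\in I}\langle e_r,a_r\rangle\le\mu_t-\mu_s+Q_I+\Big[\frac{\lambda^2b_t}2-\frac{\lambda b_s}2\|w_t-w_s\|^2\Big].$$

For a phase completed by round $T$, we have $\|w_t-w_s\|\ge\nu$ and $\lambda=\nu^2/2$. The bracket is then at most
$$\lambda^2(b_t-b_s)/2-\nu^4b_s/8 .$$
The subtracted term is twice this phase's contribution to $H_{T+1}$.

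Each epoch has at most one other phase, and its bracket is at most $\lambda^2b_{T+1}/2$. Since $\lambda^2=16^{-k}/4$ and $k\ge2$, all the brackets together sum to at most $b_{T+1}/100-2H_{T+1}$.

By (5), $\sum_IQ_I\le E_{T+1}/8$. Also $\mu_1=0$ and $\mu_{T+1}\le\sum_{t\le T}\langle e_t,u\rangle+b_{T+1}/2$. Therefore
$$\sum_{t\le T}\langle e_t,a_t-u\rangle\le0.51\,b_{T+1}+E_{T+1}/8-2H_{T+1}.$$
Substituting the definition of $b_{T+1}$ proves (a).

**(b)** The left side of (a) is at least $-T$. Thus $H_{T+1}\le CT$ and $b_{T+1}\le CT$. Throughout epoch $k$ we therefore have $96\le b_t\le Cn^{15}$.

If three consecutive phases of the epoch begin at $s<s'<s''$, then $b_{s''}\ge(1+\nu^4/16)b_s$. So the number of phases is at most $C\nu^{-4}\log n\le Ckn^4$.

**(c)** Comparing the optimality conditions for $w_t$ and $w_{t+1}$ gives
$$\|w_{t+1}-w_t\|\le(\|e_t\|+b_{t+1}-b_t)/b_t .$$
Also $\lambda\|z_{t+1}-z_t\|\le\|e_t\|/b_t$ and $\Lambda_{t+1}-\Lambda_t\le\sqrt{\delta_t}$. Writing $\lambda_t$ for the value of $\lambda$ at round $t$, we obtain
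$$\|a_{t+1}-a_t\|\le\frac{3\|e_t\|}{b_t}+\frac{\sqrt{\delta_t}}{\Lambda_t}+\nu^4\,\mathbf 1\{\text{a phase begins at }t\}+|\lambda_{t+1}-\lambda_t| .$$

The squares of the last two terms have bounded sums, by (b) and the geometric decay of $\lambda$. For the second term, $\delta_t\le4\le\Lambda_t^2$ gives
$$\sum_{t<T}\frac{\delta_t}{\Lambda_t^2}\le2\sum_{t<T}\log\Big(1+\frac{\delta_t}{\Lambda_t^2}\Big)\le4\log\Lambda_T .\tag{9}$$

For the first term, write $\|e_t\|^2/b_t^2=(E_{t+1}-E_t)/(\eta_tb_t^2)$, and note that $E_{t+1}-E_t\le1/2$. There are two cases.

- If $E_t\le\Lambda_T^2$, then (5) bounds this quantity by $(E_{t+1}-E_t)/(1+E_{t+1})$. These rounds contribute at most $\log(2+\Lambda_T^2)$.
- If $E_t>\Lambda_T^2$, then $1/\eta_t\le4\sqrt{E_t}$ and $b_t\ge E_t/8$. The quantity is then at most $256(E_{t+1}-E_t)/E_t^{3/2}$. Since $E_t>4$, these rounds contribute at most $C$.

This proves (c). ∎

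## Appendix C. Proofs of the regret bounds

### C.1. Proof of Theorem 4

We first check that the balance is never negative. It can decrease only in a search block or in the block that immediately follows one, and by at most 1 per round. A search block begins with $F_t\ge n^{14}$. That block and the next last at most $n^8+(2n)^8\le n^{14}$ rounds in total, because $n\ge4$. Hence $P_t\le E_t/10$ for all $t$.

In unpaid rounds $y_t=a_t$, so
$$\sum_{t\le T}\langle e_t,y_t-a_t\rangle\le P_{T+1}\le E_{T+1}/10 .$$
Since $\Lambda_t^2\ge\sum_{s\le t}\delta_s$, the inequality $\sum_tc_t/\sqrt{c_1+\dots+c_t}\le2\sqrt{\sum_tc_t}$ gives
$$\sum_{t\le T}\eta_t\delta_t/2\le\Lambda_{T+1}.\tag{10}$$
Summing (1) and applying Lemma 3(a), we get
$$\operatorname{Reg}_T\le26\Lambda_{T+1}+\big(\tfrac15+\tfrac1{10}-\tfrac12\big)E_{T+1}.$$
This is the first claim. The bound $52\sqrt{T+1}$ follows from $\delta_t\le4$.

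For the movement, the interpolation rule gives $\|y_{t+1}-y_t\|\le\|a_{t+1}-a_t\|+1/m$, including at block boundaries. The terms $1/m^2$ sum to $1/n$ over an epoch, so their total is bounded. Moreover,
$$\|x_{t+1}-x_t\|\le\|y_{t+1}-y_t\|+\eta_t\sqrt{\delta_t}+(\eta_t-\eta_{t+1}).$$
The second claim now follows from Lemma 3(c), from (9), and from $\sum_t(\eta_t-\eta_{t+1})\le1/2$. ∎

### C.2. Proof of Theorem 5

Fix $T$ and let $\Lambda=\max_i\Lambda_{T+1}^i$. We have $\delta_1^i\le1$ and $\delta_{t+1}^i\le L^2\sum_j\|x_{t+1}^j-x_t^j\|^2$. By Theorem 4,
$$\Lambda^2\le5+CL^2N\log\Lambda\le A\log\Lambda,\qquad\text{where }A=C'L^2N$$
for an absolute constant $C'$. This gives $\Lambda\le A$, and then $\Lambda^2\le A\log A$. The regret bound follows from Theorem 4. ∎

## Appendix D. Proof of Theorem 7

In this appendix, constants $C$ and the meaning of "large $k$" depend only on $N$, $D$ and $L$. For both choices of tolerance and all large $k$,
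$$\varepsilon\ge n^{-1/(3D)}.\tag{11}$$
By Theorem 5 and the bound $E_t^i\le t$, throughout epoch $k$ we have
$$1/\eta_t^i\le Ck .\tag{12}$$
All estimates in D.1 and D.2 hold for every realization of the coins and draws.

### D.1. Residuals are almost a function of the anchors

Call player $i$ *damped* at round $t$ if $\eta_t^i\le1/(2L\sqrt N)$. An undamped player has $E_t^i\le e^{2L\sqrt N}$. A searcher has $E_t^i\ge10B$. So for large $k$, every searcher is damped.

For $y,x\in X$, define
$$\Phi_t^i(y,x)=\begin{cases}\Pi^i\big(y^i-\eta_t^iV^i(x)\big)&\text{if }i\text{ is damped at }t,\\ y^i&\text{otherwise.}\end{cases}$$
The map $\Phi_t$ is 1-Lipschitz in $y$ and $\frac12$-Lipschitz in $x$. Hence $\Phi_t(y,\cdot)$ has a unique fixed point $\xi_t(y)\in X$, and $\xi_t$ is 2-Lipschitz. The map $\xi_t$ depends on $t$ only through the step sizes.

Put $\omega_t=\|x_t-\xi_t(y_t)\|$.

**Lemma 8.** *We have $\sum_t\omega_t^2\le C$. For every damped player $i$,*
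$$\Big\|e_t^i-\frac{y_t^i-\xi_t^i(y_t)}{\eta_t^i}\Big\|\le L\omega_t .$$

*Proof.* By contraction, $\omega_t\le2\|x_t-\Phi_t(y_t,x_t)\|$. The $i$-th component of this difference has norm at most $\eta_t^i\sqrt{\delta_t^i}$ if $i$ is damped. Otherwise it has norm at most $\eta_t^i\big(\sqrt{\delta_t^i}+\|e_t^i\|\big)$.

We have $\sum_t\delta_t^i\le\bar\Lambda^2$. The sum of $\eta_t^i\|e_t^i\|^2$ over the rounds in which $i$ is undamped is at most $e^{2L\sqrt N}+1$. This proves the first claim.

Since projections are nonexpansive, the left side of the second claim is at most $\|V^i(x_t)-V^i(\xi_t(y_t))\|\le L\omega_t$. ∎

### D.2. Spells

Fix a large epoch $k$. Call a round $t$ *eventful* if $L\omega_t>\nu$, or if at round $t$ some player changes her step size, begins a phase, or starts or stops searching.

**Lemma 9.** *Epoch $k$ has at most $Ckn^4$ eventful rounds.*

*Proof.* By Lemma 8, at most $Cn^2$ rounds have $L\omega_t>\nu$. Step sizes are nonincreasing powers of 2, so by (12) they change at most $Ck$ times. Phases are counted by Lemma 3(b).

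Between starting and stopping a search within the epoch, a player spends more than $B=n^{14}$. She spends at most $n^{15}$ in the whole epoch. So she starts or stops at most $2n+2$ times. ∎

A trial is *calm* if it contains no eventful round. A *spell* begins at the first trial of the epoch and after each trial that is not calm. It consists of the consecutive calm trials from that point on, and it may be empty. There are at most $Ckn^4$ spells, and each begins at a stopping time.

Consider a spell beginning at round $\sigma$. Let $R$ be the set of searchers at round $\sigma$. For $v\in\prod_{i\in R}X^i$, let $y(v)$ be the profile that equals $v$ on $R$ and equals $a_\sigma^j$ for each $j\notin R$. Define
$$f^i(v)=\frac{v^i-\xi_\sigma^i(y(v))}{\eta_\sigma^i},\qquad i\in R .$$
These functions are determined by the history before round $\sigma$. By (12), they are $M$-Lipschitz for a deterministic $M\le Ck$, and we may assume $M\ge1$. We need three facts.

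**(F1)** *If none of the rounds $\sigma,\dots,t$ is eventful, then $\|e_t^i-f^i(y_t^R)\|\le\varepsilon/10$ for all $i\in R$.*

During these rounds, $R$ and the step sizes do not change. Each non-searcher has $y_t^j=a_t^j$ and stays in one phase, so
$$\|a_t^j-a_\sigma^j\|\le2\nu+\lambda\le3\nu .$$
By Lemma 8, the error in (F1) is at most $\nu+Ck\nu$. By (11), this is at most $\varepsilon/10$ for large $k$.

**(F2)** *For every $U\subseteq R$ and every fixed $v^{R\setminus U}$, there is $v^U$ such that $f^i(v)=0$ for all $i\in U$.*

This is Brouwer's theorem applied to the map $v^U\mapsto\xi_\sigma^U(y(v))$.

**(F3)** *Let $r=\varepsilon/(4M\sqrt N)$ and $p=r^D$. Given any targets for the active searchers, with probability at least $p$ each of their draws lands within $r$ of its target. In that case, each $f^i$ is within $\varepsilon/4$ of its value at the targets. For large $k$, we have $p\ge n^{-1/2}$.*

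Shrinking $X^i$ by the factor $r$ about the target gives a subset of $X^i$ within distance $r$ of the target. Its relative volume is at least $r^{d_i}$. The second sentence of (F3) follows from the Lipschitz bound. The last follows from (11), since $p\ge n^{-1/3}(Ck)^{-D}$.

### D.3. The search succeeds

A calm trial is *good* if no player is active in it and every searcher satisfies $\|e_t^i\|\le\tau^i+\varepsilon$ in all its rounds. Any other calm trial is *bad*.

**Lemma 10.** *Condition on the history up to the start of a trial, and suppose that all earlier trials since the beginning of the current spell were calm. With probability at least $1/n$, the spell has no bad trial after this one.*

*Proof.* At the start of a block of this trial, let $U$ be the set of active searchers. Let $q^{R\setminus U}$ be the destinations of the passive searchers. Call the state *closed* if
$$\|f^i(v^U,q^{R\setminus U})\|\le\tau^i+\varepsilon/2\qquad\text{for all }i\in R\setminus U\text{ and all }v^U .\tag{13}$$
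Say that *closure* occurs at the first block of the trial that starts in a closed state.

Consider a modified process in which the next coin of each searcher is prescribed instead of tossed. It shows tails if closure has not yet occurred, and heads otherwise. Each prescription is determined before the corresponding toss, and there are at most $N$ of them. Hence the true probability of any event is at least $2^{-N}$ times its probability in the modified process.

We work in the modified process from now on. If an eventful round occurs in this trial, the spell ends and the conclusion holds trivially.

*Before closure.* Suppose a block starts before closure and before any eventful round. Then some passive searcher $i$ and some $v^U$ violate (13). By (F3), with probability at least $p$ the active searchers draw destinations within $r$ of $v^U$. In that case, either the block contains an eventful round, or by (F1) its last round has
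$$\|e_t^i\|>\tau^i+\varepsilon/2-\varepsilon/4-\varepsilon/10>\tau^i .$$
In the second case, player $i$ tosses tails and $U$ grows.

The set $U$ grows at most $N$ times. So the expected number of blocks that start before closure and before any eventful round is at most $(N+1)/p$. By Markov's inequality, the probability that neither has occurred by the start of the trial's last block is at most
$$\frac{N+1}{p(n-1)}\le\frac12$$
for large $k$.

*After closure.* Let $\tau_0^i$ be the threshold of a passive searcher $i$ at closure. She has not yet used her prescribed coin, since an earlier toss would have made her active.

As long as $U$ is unchanged and no eventful round occurs, (13) and (F1) give $\|e_t^i\|\le\tau_0^i+\varepsilon$. She therefore tosses at most once. That toss shows heads and raises her threshold to $\tau_0^i+\varepsilon$. Consequently $U$ does not change during the rest of the trial.

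By (F2) and (F3), with conditional probability at least $p$, the draws in the last block give $\|f^i\|\le\varepsilon/4$ for all $i\in U$. Suppose this happens. At the next trial these players become passive, with threshold $\varepsilon$. By (F1), their residuals stay below $\varepsilon$, so they toss no coins.

The other searchers still satisfy $\|e_t^i\|\le\tau_0^i+\varepsilon$, so none of them ever tosses tails. Thus no searcher changes her destination for the rest of the spell, and all its later trials are good.

The conclusion therefore has probability at least $p/2$ in the modified process. Its true probability is at least $2^{-N-1}p$, which is at least $1/n$ for large $k$. ∎

Let $Y$ be the number of bad trials in a spell. Apply Lemma 10 to the trial that follows the $j$-th bad trial, or to the first trial if $j=0$. This gives
$$\mathbb P(Y\ge j+2)\le(1-1/n)\,\mathbb P(Y\ge j).$$
Hence $\mathbb E\,Y\le2n$, conditionally on the history at the beginning of the spell. Together with Lemma 9, this shows that
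$$\mathbb E[\text{number of trials in epoch }k\text{ that are not good}]\le Ckn^5 .\tag{14}$$

### D.4. Conclusion

Fix a player and drop her index.

**Spending.** Each trial lasts $n^9$ rounds. By (14), her expected spending in the trials of epoch $k$ that are not good is at most $Ckn^{14}$.

In a good trial she pays only if she is a searcher, and then at most $\tau+\varepsilon$ per round. She tosses at most $n^7$ coins in the epoch. A run of $9k$ heads therefore has probability at most $n^72^{-9k}=n^{-2}$. Without such a run, $\tau\le9k\varepsilon$ throughout the epoch.

Her expected spending in epoch $k$ is thus at most
$$Ckn^{14}+10k\varepsilon n^{15}+n^{13}\le Ck\varepsilon_kn^{15}.$$
Let $T$ be the last round of epoch $k$, so that $n^{15}\le T\le2n^{15}$. Sum the last bound over epochs, using $\varepsilon_j\le2^{k-j}\varepsilon_k$ for $j\le k$. The finitely many small epochs are absorbed into the constant. We obtain
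$$\mathbb E\,P_{T+1}\le Ck\varepsilon_kT .\tag{15}$$

**Rounds without search.** Let $\mathcal S$ be the set of rounds up to $T$ in which she is not searching. At the start of the last block contained in $\mathcal S$, her balance is below $2n^{14}$. Her earnings at that time are therefore below $20n^{14}+10P_{T+1}$. The block itself adds at most $n^8$. Hence
$$\sum_{t\in\mathcal S}\eta_t\|e_t\|^2\le21n^{14}+10P_{T+1}.$$

Every round outside $\mathcal S$ is paid. By (12) and the Cauchy–Schwarz inequality,
$$\sum_{t\le T}\|e_t\|\le P_{T+1}+\sqrt{CkT\,(n^{14}+P_{T+1})}.$$
By (15), Jensen's inequality and $\varepsilon_k\ge1/n$, the expectation of the right side is at most $Ck\sqrt{\varepsilon_k}\,T$.

**The gap.** Summing (2) and using (10), we find that her total gap up to round $T$ is at most $\sum_{t\le T}\|e_t\|+\bar\Lambda$. Summing over players proves (3) at the last round of each large epoch. It holds for the small epochs after enlarging $C$, since $\operatorname{Gap}\le N$.

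Gaps are nonnegative, and consecutive epoch endpoints have bounded ratios. So (3) holds at every round. The stated rates follow from $k=\frac1{15}\log_2T+O(1)$.

Finally, by Markov's inequality, the average gap at the end of epoch $k$ exceeds $k^3\sqrt{\varepsilon_k}$ with probability at most $C/k^2$. Since $k^3\sqrt{\varepsilon_k}\to0$, the Borel–Cantelli lemma shows that the average gap tends to zero almost surely along the epoch endpoints. By the bounded ratios, it does so along all $T$.

By compactness, $\operatorname{Gap}$ is bounded away from zero on the set of profiles at distance at least $\rho$ from every Nash equilibrium. The fraction of rounds spent in that set therefore tends to zero. ∎
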